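\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bT}{\mathbb T}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\La}{\Lambda}
\newcommand{\tLa}{\widetilde\Lambda}
\newcommand{\ph}{\varphi}
\newcommand{\tph}{\widetilde\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\chom}{{\mathcal H}om}
\newcommand{\muhom}{\mu hom}
\newcommand{\msh}{\mu\mathrm{sh}}
\newcommand{\MS}{\operatorname{SS}}
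\newcommand{\pr}{\mathrm{pr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On the microlocal description of local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper we classify local systems over non-archimedean fields by microlocal perverse sheaves. The result is a topological counterpart of the description of Higgs bundles by sheaves on spectral varieties \cite{BNR}. It holds in every dimension and every rank, and the spectral variety may have arbitrary singularities.

Let $X$ be a compact connected complex manifold of dimension $n$. The problem behind the codimension-three theorem of Kashiwara and Vilonen \cite{KV1,KV2}, and behind \cite{GMV}, is to describe a perverse sheaf on $X$ by data living on its characteristic variety. For a local system this variety is the zero section, and nothing is gained. Over a local field there is a second candidate. If $X$ is K\"ahler, the harmonic maps of Gromov and Schoen \cite{GS} attach to an irreducible local system a multivalued holomorphic $1$-form \cite{Ka,E}. Its graph, the {\em spectral variety}, is a compact Lagrangian subvariety of $T^*X$. We show that the microlocal description succeeds on this variety.

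Let $\Sigma\subset T^*X$ be any compact complex Lagrangian subvariety, and let $\lambda$ be the canonical $1$-form. The projection $\pi\colon\Sigma\to X$ is finite, and it is a covering outside a nowhere dense analytic set $D\subset X$. For a ring $R$ we write $\Per_\Sigma(R)$ for the category of microlocal sheaves on $\Sigma$ whose microstalks are free $R$-modules of finite rank placed in degree zero. Its objects are local on $\Sigma$. When $\Sigma$ is smooth they are local systems twisted by a class in $H^2(\Sigma,\pm1)$.

Let $K$ be a complete discretely valued field, with valuation ring $\fo$, uniformizer $\varpi$ and residue field $k$. We write norms logarithmically, so that $\nu(c)=\log|c|$ and $\nu(\varpi)=-h<0$. An {\em action} on $\Sigma$ is a continuous function
\begin{equation}
\ph\colon\Sigma\to\R/h\Z\qquad\text{with}\qquad d\ph=\Re\lambda+\omega ,
\end{equation}
where $\omega$ is a small closed form which is locally pulled back from $X$; see section~\ref{setup}. The term $\omega$ serves to make the periods discrete. Every $\Sigma$ has actions, for a suitable normalization $h$ of the absolute value. A {\em branch} of $\ph$ is a real valued local lift of $\ph$ on one sheet of $\Sigma$ over $X-D$. We write $\Loc_\ph(X,K)$ for the category of $K$-local systems on $X$ with a continuous ultrametric norm $\nu$ such that
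\begin{equation}\label{split}
\parbox{62ex}{locally on $X-D$ there are a flat basis $(v_a)$ and branches $\ph_a$ of $\ph$ with $\nu\bigl(\sum c_av_a\bigr)=\max_a\bigl(\nu(c_a)+\ph_a\bigr)$.}
\end{equation}
Morphisms are required not to increase norms. For $\omega=0$ these are the pluriharmonic norms whose spectral variety lies in $\Sigma$ and whose values are given by $\ph$.

\begin{thm}\label{main}
For every $\Sigma$ and every action $\ph$ there is an equivalence of categories
$$\Phi\colon\Per_\Sigma(\fo)\longrightarrow\Loc_\ph(X,K).$$
Moreover $\Ext^\bullet(F,G)\otimes_\fo K\cong H^\bullet\bigl(X,\chom(\Phi F,\Phi G)\bigr)$ as modules over $H^\bullet(X,K)$.
\end{thm}

On a K\"ahler manifold no irreducible local system is missed.

\begin{thm}\label{all}
Let $X$ be K\"ahler, let $K$ be a local field, and let $V$ be an irreducible $K$-local system with spectral variety $\Sigma$. After a finite extension of $K$ there are an action on $\Sigma$ and an $F\in\Per_\Sigma(\fo)$ with $V\cong\Phi F$. One can take $\omega$ arbitrarily small. One can take $\omega=0$ if the periods of $\Re\lambda$ lie in $h\Q$, which is automatic when $\Sigma$ is locally irreducible.
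\end{thm}

For example, let $\Sigma$ be smooth and connected, of degree $r$ over $X$. Then the irreducible $K$-local systems of rank $r$ with spectral variety $\Sigma$, if there are any, form a torsor under $\Hom(\pi_1(\Sigma),\fo^\times)$. Read in the other direction, theorem~\ref{main} carries Hodge theory over to singular Lagrangians:

\begin{thm}\label{HL}
Let $\kappa$ be a K\"ahler class on $X$ and let $F,G\in\Per_\Sigma(\C)$ be semisimple. Then $\kappa^i\colon\Ext^{n-i}(F,G)\to\Ext^{n+i}(F,G)$ is an isomorphism for all $i\ge0$.
\end{thm}

For curves, the passage from local systems on a smooth spectral curve to local systems on the base is the non-abelianization of Gaiotto, Moore and Neitzke \cite{GMN}; see also \cite{IM,Nh,CN}, and \cite{KNPS} for the relation with buildings. The closest earlier theorem is due to Kuwagaki \cite{Ku}. He constructs this passage over the Novikov field for smooth meromorphic spectral curves with simple branching and a dense set of phases. Solomon and Verbitsky \cite{SV} show that a smooth complex Lagrangian in a hyperk\"ahler manifold bounds no holomorphic discs at a generic phase. Shende \cite{Sh} uses this to produce microlocal sheaves, and comparisons of local and global categories are part of the program of Kontsevich and Soibelman \cite{KoS}. What is new here is that dimension and singularities are arbitrary, that the functor is an equivalence, and that all irreducible local systems over local fields are reached. The functor $\Phi$ depends on auxiliary choices, as does a spectral network. Perverse sheaves other than local systems are not treated.

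The action lifts $\Sigma$ to a Legendrian over $X\times\R/h\Z$, as in \cite{T,AI}. This Legendrian returns to itself under translation along the circle, and the returns may carry obstructions. We record the imaginary part of $\int\lambda$ as well, so that the circle becomes a torus, and we translate in an irrational direction. The Legendrian then never returns. This is our form of the idea of a generic phase. It allows us to follow the method which Guillermou \cite{G} introduced for exact Lagrangians.

\section{The set up}\label{setup}

The coefficient ring $R$ is a field or a complete discrete valuation ring. We work in unbounded derived $\infty$-categories. All functors, including $\Hom$ and limits, are derived, and the word {\em sheaf} is reserved for complexes concentrated in degree zero. We write $\MS(A)$ for the micro-support with the zero section removed. We use freely the estimates of \cite[\S5.4]{KS}, recalled in this setting in \cite[\S2]{KL}. The micro-support of a limit or colimit lies in the closure of the union of the micro-supports \cite{GV}.

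As $\Sigma$ is Lagrangian, $\lambda$ has near each point of $\Sigma$ a continuous primitive $f$ with analytic graph, unique up to a constant. Call a function or a form on $\Sigma$ {\em basic} if locally on $\Sigma$ it is pulled back from a $C^\infty$ one on $X$. The sheaf of basic functions is acyclic, because $\pi$ is finite and the direct image of this sheaf is a $C^\infty_X$-module. We may therefore fix a space $E$ of closed basic real $1$-forms which maps isomorphically to $H^1(\Sigma,\R)$. Fix a hermitian metric on $X$. We call $\omega\in E$ {\em small} if
\begin{equation}\label{small}
|\omega(p)-\omega(p')|\le\tfrac14\,|\Re(p-p')|\qquad\text{whenever }\pi(p)=\pi(p').
\end{equation}
The left side vanishes near the diagonal, so the small forms are a neighborhood of $0$ in $E$. Choosing $\omega$ so that $\Re\lambda+\omega$ has rational periods, we obtain an action.

Fix an action $\ph$. After rescaling we may assume that $h=1$. Put $Y=X\times\R/\Z$ and
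$$\La=\bigl\{\bigl(\pi(p),\ph(p);\ \sigma(dt-d\ph(p))\bigr)\mid p\in\Sigma,\ \sigma<0\bigr\}\subset T^*Y ,$$
where $d\ph(p)=\Re p+\omega(p)$. We call $\La$ the {\em conormal set} of $\ph$, and use the same term for other functions on $\Sigma$. Its image under $\pr\colon T^*Y\to Y$ is the {\em front}. By \eqref{small} we have $\La/\R_{>0}\cong\Sigma$.

Let $\msh_\Sigma(R)$ be the category of microlocal sheaves supported on $\La$; see \cite{G,N,NS}. It consists of the global sections of the stack obtained by localizing complexes on $Y$ at the points of $\La$. It does not depend on $\ph$, since two actions are locally related by a diffeomorphism $(x,t)\mapsto(x,t+w(x))$. For the same reason $\La$ is locally diffeomorphic to a subanalytic set. Near a point over $X-D$ an object is represented by a constant complex on $\{t>\ph\}$, extended by zero. This constant complex is its {\em microstalk}. This completes the definition of $\Per_\Sigma(R)\subset\msh_\Sigma(R)$, and $\Ext$ is computed in $\msh_\Sigma(R)$. In comparison with the conic theory of \cite{W,KV1,CKNS}, we have fixed the argument of the covector dual to the action.

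Let $D_\La(Y)$ consist of the complexes with $\MS\subset\La$, and let $\mu\colon D_\La(Y)\to\msh_\Sigma(R)$ be the natural functor. We use the following standard facts; see \cite[\S6.1]{KS}, \cite[Part 10]{G}, \cite[\S3]{N} and \cite{NS}.
\begin{equation}\label{limits}
\parbox{64ex}{The category $\msh_\Sigma(R)$ has all limits. The functor $\mu$ and the microstalks preserve limits, and the microstalks detect isomorphisms.}
\end{equation}
\begin{equation}\label{cutoff}
\parbox{64ex}{Morphisms are computed by $\muhom$. A germ at $p\in\La$ is represented by a complex whose whole micro-support near $\pr(p)$ lies in the germ of $\La$ at $p$.}
\end{equation}

Next let $G$ be one of $\R$, $\R/\Z$, $\C$ or a quotient of $\C$ by a lattice, with a chosen tangent vector $\beta$. For $\R$ and $\R/\Z$ we take $\beta=1$. For a complex $A$ on $X\times G$ we write $A(c)$ for its translate by $c\in G$, and $A(a)$ for $A(a\beta)$ when $a\in\R$. With $*$ denoting convolution, put
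$$A_a=A*R_{(0,a]\beta}[1]\qquad(a>0).$$
We call $A$ {\em directed} if the covectors in $\MS(A)$ are non-positive on $\beta$. It is equivalent to ask that $A*R_{[0,a)\beta}=0$ for all $a>0$, and this can be checked on each line parallel to $\beta$. On directed complexes there are natural maps $\tau_a$, compatible with composition, and triangles
$$A(a)\xrightarrow{\ \tau_a\ }A\longrightarrow A_a\longrightarrow ;$$
see \cite{T,G}. The map $\tau_a$ vanishes on $A_a$. On $Y$ we write $T$ for the endomorphism $\tau_1$. If $A\in D_\La(Y)$ and $0<a<1$, then $\MS(A(a))$ misses $\La$. Hence $A_a$ represents $\mu A$ along $\La$, and $\mu(T)=0$.

For $U\subset X$ open define a complex $H_U(A,B)$ on $G$ by
$$\Hom\bigl(C,H_U(A,B)\bigr)=\Hom_{U\times G}(A*C,B).$$
Its costalk at $c$ is $\Hom_{U\times G}(A(c),B)$. It is the direct image of $\chom(p_1^*A,s^!B)$ from $U\times G\times G$, where $s$ is addition. Suppose that all covectors in $\MS(A)$ and $\MS(B)$ have non-zero $G$-component, and that $U$ is $X$ or a small ball. Then all the operations involved are non-characteristic, and we obtain:
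\begin{equation}\label{estimate}
\parbox{64ex}{A covector $(c;\pm\zeta)$ lies in $\MS(H_U(A,B))$ only if there are $(y,z;\xi,\zeta)\in\MS(A)$ and $(y,z+c;\xi',\zeta)\in\MS(B)$ such that either $\xi=\xi'$, or $y\in\partial U$ and $\xi-\xi'$ is conormal to $\partial U$.}
\end{equation}

Let $A\in D_\La(Y)$ and $y\in Y$. The stalk $A_y$ is isomorphic to the stalks just below $y$. We write $A_{y+}$ for the stalk just above $y$. Over a general point of $X$, the cone of $A_y\to A_{y+}$ is a microstalk if $y$ is on the front, and is zero otherwise. Since $A$ is locally constant off the front, statements about its stalks and the maps $\tau_a$ may be checked over general points of $X$.

The next lemma is a form of Sato's triangle; compare \cite{G,KL}.

\begin{lem}\label{sato}
Let $A,B\in D_\La(Y)$.
\begin{enumerate}
\item[(i)] There is a triangle $S(A,B)\to\chom(A,B)\to\pr_*\bigl(\muhom(A,B)|_\La\bigr)$ with $S(A,B)_y=\Hom(A_{y+},B_y)$.
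\item[(ii)] $\varinjlim_{\ep\to0}\chom(A,B_\ep)\cong\pr_*\bigl(\muhom(A,B)|_\La\bigr)$.
\item[(iii)] $\Hom(A,B_a)\cong\Hom(\mu A,\mu B)$ for $0<a\le1$.
\end{enumerate}
Statements {\rm(i)} and {\rm(ii)} are local.
\end{lem}

\begin{proof}
In Sato's triangle, $S(A,B)$ is the restriction to the diagonal of $\chom(p_1^*A,p_2^*B)$. Its stalk at $y=(x,t)$ is the colimit of
$$\Hom\bigl(\Gamma_c(W,A)[\dim_\R Y],\,\Gamma(W,B)\bigr)$$
over neighborhoods $W$ of $y$. Take $W=U\times(t-a,t+a)$, with $a$ small and $U$ a ball so small that the front meets $W$ only at heights within $a/2$ of $t$. As $A$ and $B$ are directed, the first argument may be computed on the top of $W$ and the second on the bottom. They are $A_{y+}$ and $B_y$. This gives (i).

The same formula holds with $B(\ep)$ in place of $B$, and shows that $\varinjlim S(A,B(\ep))=S(A,B)$. Also $S(A,B(\ep))=\chom(A,B(\ep))$, because the micro-supports are disjoint. This gives (ii).

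By \eqref{estimate}, $H_X(A,B)$ is locally constant outside $0$. For $0<\ep<a\le1$ the cone of $\Hom(A,B(a))\to\Hom(A,B(\ep))$ is a shift of $\Hom(R_{(-a,-\ep]},H_X(A,B))$, which therefore vanishes. So $\Hom(A,B_a)$ does not depend on $a\in(0,1]$, and (iii) follows from (ii) as $Y$ is compact.
\end{proof}

If $B_y=0$ then $S(A,B)_y=0$. Together with \eqref{cutoff} this proves:

\begin{lem}\label{germs}
The germs at $y$ of complexes $A$ with $\MS(A)\subset\La$ and $A_y=0$ form a category equivalent to the product of the stalks of $\msh_\Sigma$ at the points lying over $y$.
\end{lem}

\section{Sheaves attached to norms}\label{norms}

In this section $K$ may also be a field with the trivial valuation. A basis $(v_a)$ {\em splits} a norm $\nu$, with {\em levels} $\nu(v_a)$, if $\nu(\sum c_av_a)=\max(\nu(c_a)+\nu(v_a))$. Any two norms are split by a common basis, and a basis splits $\nu$ if and only if $\nu(v_1\wedge\dots\wedge v_r)=\sum\nu(v_a)$; see \cite{GI}. Continuity of a family of norms refers to the distance $\sup_{v\ne0}|\nu(v)-\nu'(v)|$.

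Let $V$ be a local system on a real manifold $P$, with a continuous norm $\nu$. We define a subsheaf $N(\nu)$ of the pull-back of $V$ to $P\times\R$ by
$$N(\nu)_{(y,t)}=\{v\in V_y\mid\nu_y(v)<t\}.$$

\begin{lem}\label{removal}
Let $\La'\subset T^*(P\times\R)$ be closed outside the zero section and conic, with finitely many rays in each fiber. Let $Z\subset P$ be closed and subanalytic of codimension at least two. Suppose that $\nu$ is locally split on $P-Z$, with smooth levels whose differentials are bounded and whose conormal sets lie in $\La'$. Then $\MS(N(\nu))\subset\La'$.
\end{lem}

\begin{proof}
This is clear over $P-Z$. General segments miss $Z$, so the functions $\nu(v)$ are locally Lipschitz with a common constant $C$. Hence $N(\nu)$ is locally a sheaf for the topology defined by the cone $t\ge C|y|$. By \cite[Proposition 5.2.3]{KS}, its covectors $\eta\,dy+\sigma\,dt$ satisfy $|\eta|\le C|\sigma|$.

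Suppose that $S=\MS(N(\nu))-\La'$ is not empty. Stratify $Z$, and choose a point of $S$ over a stratum $Z_0$ of the largest possible dimension. Near the fiber of this point, $S$ lies over $Z_0\times\R$. Since $S$ is involutive, it is invariant under translation by conormal vectors to $Z_0$ as long as $\La'$ is avoided \cite[6.5.2 and 6.5.4]{KS}. An affine space of dimension at least two stays connected when finitely many points are removed. So $S$ contains covectors with $\sigma$ fixed and $\eta$ unbounded, a contradiction.
\end{proof}

\begin{lem}\label{box}
Let $P=I\times P'$, where $I$ is a compact interval and $P'$ is contractible. Suppose that $\MS(N(\nu))$ lies in the conormal sets of the graphs $t=\ph_i+c$, where $\ph_1,\dots,\ph_d$ are smooth and $c\in\nu(K^\times)$. Suppose that over each arc $I\times\{y'\}$ two of these graphs meet at most once, transversally, and not at an end. Then one basis splits $\nu$ on all of $P$, with levels among the $\ph_i+c$.
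\end{lem}

\begin{proof}
For $v\ne0$ the function $\nu(v)$ runs along the graphs. We claim that on an arc it has no concave corner. Otherwise take a line through the corner which lies above $\nu(v)$ and whose slope is not the slope of any graph there. Then $v$ is a section of $N(\nu)$ above this line. By the definition of the micro-support it extends to the corner, which is absurd. So $\nu(v)$ can only pass to a graph which overtakes the present one. Such a graph is higher at the right end of the arc.

Choose a basis $(v_a)$ which splits the norms at both ends of one arc, and let $\psi_a$ be the graph followed by $\nu(v_a)$ at the left end. The continuous function $\delta=\nu(v_1\wedge\dots\wedge v_r)$ is congruent modulo $\nu(K^\times)$ to $\sum m_i\ph_i$, where the $m_i$ are the ranks of the microstalks. It equals $\sum\psi_a$ at the left end, hence everywhere. At the right end we have $\nu(v_a)\ge\psi_a$ and $\sum\nu(v_a)=\delta$, so $\nu(v_a)=\psi_a$ there. By continuity this equality holds at both ends of every arc, and by the claim it holds on $P$. Thus $\sum\nu(v_a)=\delta$ on $P$.
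\end{proof}

Now let $K$ be discretely valued and $P=X$. Multiplication by $\varpi$ identifies $N(\nu)_{(x,t+1)}$ with $N(\nu)_{(x,t)}$, so $N(\nu)$ descends to $Y$.

\begin{prop}\label{dictionary}
{\rm(i)} The functor $\nu\mapsto N(\nu)$ identifies $\Loc_\ph(X,K)$ with the category of sheaves $N\in D_\La(Y)$ whose stalks are free $\fo$-modules of finite rank and on which $T=\varpi$.

{\rm(ii)} A germ of an object of $\Per_\Sigma(k)$ is represented by $N(\nu)$, where $\nu$ is a continuous norm on a constant local system over the trivially valued field $k$.
\end{prop}

\begin{proof}
(i) By lemma~\ref{removal}, $N(\nu)$ has the stated properties. Conversely, on such an $N$ the maps $\tau_a$ are injective, and they are bijective on $N\otimes K$. So $N\otimes K$ has no microstalks and is a local system. The pull-back of $N$ to $X\times\R$ is an increasing family of lattices in it, that is, a norm. The norm is continuous because $N$ is locally constant off the front. It satisfies \eqref{split} by lemma~\ref{box}, applied to short arcs in a general direction. Maps of sheaves commute with the $\tau_a$, so they are the maps which do not increase norms.

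(ii) Take the representative of lemma~\ref{germs}. It vanishes below the front. Over a general point, crossing the front upwards is an extension by a microstalk. Hence it is a subsheaf of a constant sheaf, and we conclude as in (i).
\end{proof}

By (ii) and lemma~\ref{sato}(ii), $\muhom$ between objects of $\Per_\Sigma(k)$ has no negative cohomology. So morphisms between such objects may be glued in the usual way.

\section{The reduction}

In this section we deduce theorem~\ref{main} from the following statement, in which $R=\fo$. It is proved in the next two sections.

\begin{thm}\label{section}
There are a full stable subcategory $\cC\subset\msh_\Sigma(\fo)$, closed under limits and containing the image of $\Per_\Sigma(k)$, and an exact $\fo$-linear functor $Q\colon\cC\to D_\La(Y)$, such that
$$\mu\circ Q\cong\mathrm{id}\qquad\text{and}\qquad QF\cong\varprojlim QF/T^m .$$
The functor $Q$ commutes with the action of $H^\bullet(X,\fo)$ on morphisms.
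\end{thm}

Here and below quotients denote cones. Let $F\in\Per_\Sigma(\fo)$. By \eqref{limits} we have $F=\varprojlim F/\varpi^m$, so $F\in\cC$. A general stalk of $QF/T$ is an iterated extension of microstalks, hence is free, say of rank $r$. It follows that $QF$ is a sheaf with stalks $\fo[[T]]^r$. We set
\begin{equation}
\Phi F=QF/(T-\varpi).
\end{equation}
By proposition~\ref{dictionary} this is an object of $\Loc_\ph(X,K)$. Since $\mu(T)=0$, its microstalks are those of $F/\varpi$.

We now construct the inverse. Let $N\in\Loc_\ph(X,K)$. Then $\mu N$ is represented by the sheaf $N_{1/2}$ of $k$-vector spaces, so it comes from $\Per_\Sigma(k)$. As $N/\varpi=N_1$, lemma~\ref{sato}(iii) gives
$$\Hom(QG,N/\varpi)=\Hom(G,\mu N)\qquad(G\in\cC).$$
Representable functors on $\cC$ are closed under extensions and limits, and $N=\varprojlim N/\varpi^m$. Hence $G\mapsto\Hom(QG,N)$ is represented by a $\varpi$-adically complete object $\Psi N$ with $\Psi N/\varpi=\mu N$. Its microstalks are complete, and their reductions are finite dimensional and lie in degree zero. So $\Psi N\in\Per_\Sigma(\fo)$. Since $T=\varpi$ on $N$, we get
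$$\Hom^0(F,\Psi N)=\Hom^0(QF,N)=\Hom^0(\Phi F,N).$$
Let $u\colon F\to\Psi N$ correspond to $u'\colon\Phi F\to N$. On microstalks $u'$ is the reduction of $u$ modulo $\varpi$. By Nakayama's lemma, $u$ is an isomorphism if and only if $\mu(u')$ is. The same is true of $u'$, since the general stalks of $\Phi F/\varpi$ and $N/\varpi$ are filtered by the microstalks. Taking $u$ or $u'$ to be the identity, we see that $\Phi$ and $\Psi$ are inverse equivalences.

It remains to compare cohomology. Put $N=\Phi F$, $N'=\Phi G$ and $L=N'\otimes K$. The complex $\muhom(N,N')|_\La$ is killed by $\varpi=T$, so lemma~\ref{sato}(i) gives $\Hom(N,N')\otimes K\cong\Hom(N,L)$. For $B=N'$ and $B=L$ the map $T-\varpi$ is zero on $B$, so there are exact sequences
$$0\to\Hom^{i-1}(QF,B)\to\Hom^i(N,B)\to\Hom^i(QF,B)\to0 .$$
Comparing them, we see that $\Hom^i(QF,N')\otimes K\to\Hom^i(QF,L)$ is both injective and surjective. Its source is $\Ext^i(F,G)\otimes K$, because $\Psi N'=G$. Its target is $\Hom^i(QF[T^{-1}],L)$. Now local systems on $Y$ are local systems of $\fo[T^{\pm1}]$-modules on $X$, and $\fo[T^{\pm1}]/(T-\varpi)=K$. So the target is the $i$-th cohomology of $X$ with coefficients in $\chom$ of the two $K$-local systems. All these maps are linear over $H^\bullet(X,\fo)$. This proves theorem~\ref{main}.

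\section{The local case}

Fix $\beta\in\C$ with $\Re\beta=1$. Let $\xi\in\Sigma$ and $x=\pi(\xi)$. In this section $\Sigma$ stands for its germ at $\xi$, lying over a small neighborhood $U$ of $x$ which we shrink when needed. Let $f$ be the primitive of $\lambda$ with $f(\xi)=0$, and put
$$\tLa(f)=\bigl\{\bigl(\pi(p),f(p);\ \Re\zeta(dz-df(p))\bigr)\mid p\in\Sigma,\ \zeta\in\C^\times\bigr\}\subset T^*(U\times\C).$$
Let $\nu$ be a continuous norm on a constant local system $V$ over the trivially valued field $k$, such that $\MS(N(\nu))$ lies in the conormal set of $\Re f$. We lift $N(\nu)$ from $U\times\R$ to $U\times\C$.

\begin{prop}\label{model}
There is a directed sheaf $M$ on $U\times\C$, with all $\tau_a$ injective, such that
$$\Re_!M\cong N(\nu)\qquad\text{and}\qquad\MS(M_\ep)\subset\tLa(f)+[0,\ep]\beta\quad\text{for all }\ep>0 .$$
\end{prop}

We first rotate the norm. The argument follows the deformation of Stokes structures in \cite{M}.

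\begin{lem}\label{rotation}
Let $J'$ be a bounded open interval containing $0$. Then $\nu$ extends to a Lipschitz norm $(\nu^\theta)_{\theta\in J'}$ on $U\times J'$, with $\nu^0=\nu$, whose sheaf has micro-support in the conormal set of $\Re(e^{-i\theta}f)$.
\end{lem}

\begin{proof}
Write $f_j$ for the values of $f$ on the sheets. Let $Z\subset U$ be a hypersurface containing $x$, $D$ and the points where two $f_j$ agree. Resolve $Z$ to a normal crossing divisor and take the real oriented blow-up along it. Let $B$ be the fiber over $x$. It is compact, and every neighborhood of $B$ contains the preimage of a neighborhood of $x$.

Near a point of $B$, let the divisor be $y_1\cdots y_l=0$. The $f_j$ are holomorphic in roots of $y_1,\dots,y_l$ and in the other coordinates. So $f_j-f_{j'}$ is a unit times a non-constant monomial. Its argument $\alpha_{jj'}$ is continuous on the blow-up. It increases, at a rate bounded away from zero, when $y_1,\dots,y_l$ are rotated simultaneously.

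Suppose that $\nu^{\theta_1}$ is given on $U-Z$ and is locally split with levels $\Re(e^{-i\theta_1}f_j)$. Cover $B$ by finitely many small boxes $\Omega_a$, fibered by arcs of rotation, whose traces on $U-Z$ satisfy the hypotheses of lemma~\ref{box}. Choose a splitting basis on each, and open sets $\Omega'_a\Subset\Omega_a$ which still cover $B$. On $\Omega_a$ define $\nu^\theta$ by the same basis, with the levels $\Re(e^{-i\theta}f_j)$.

Let $b\in B\cap\overline{\Omega'_a}\cap\overline{\Omega'_{a'}}$. Suppose that near $b$ a vector of sheet $j$ in one of the two bases involves a vector of sheet $j'\ne j$ of the other. Then $\cos(\alpha_{jj'}-\theta_1)\ge0$ on the component of $b$ in $\Omega_a\cap\Omega_{a'}$. This component contains an arc of rotation of definite length centered at $b$. Hence $\cos(\alpha_{jj'}(b)-\theta)>0$ for $|\theta-\theta_1|\le\delta$, where $\delta>0$ depends only on the boxes. So for these $\theta$ the two definitions of $\nu^\theta$ agree near $b$, and the local definitions glue near $B$.

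The same argument shows that the germ of this extension along $B\times\{\theta_1\}$ does not depend on the bases. The boxes chosen for $\theta_1$ serve for all nearby angles, so $\delta$ can be taken independent of $\theta_1$. In finitely many steps we obtain a locally split norm on $(U-Z)\times J'$. It is Lipschitz, so it extends to $U\times J'$. Now apply lemma~\ref{removal}.
\end{proof}

\begin{proof}[Proof of proposition~\ref{model}]
Put $\theta_0=\arg\beta$ and $J=[\theta_0-\pi/2,\theta_0+\pi/2]$. Then $J\subset(-\pi,\pi)$, and $0$ is interior to $J$. Take $J'$ slightly larger than $J$, and let $\cG$ be the sheaf on $U\times J'\times\R$ given by lemma~\ref{rotation}. Consider
$$U\times J'\times\R\xleftarrow{\ r\ }U\times J'\times\C\xrightarrow{\ s\ }U\times\C,\qquad r(y,\theta,z)=\bigl(y,\theta,\Re(e^{-i\theta}z)\bigr),$$
where $s$ is the projection, and set $M=s_!\bigl((r^*\cG)_{\{\theta\in J\}}\bigr)[1]$.

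We first find the support of $M$. The covectors of $r^*\cG$ are negative multiples of the differential of $\Re(e^{-i\theta}(z-f))$, at points where this function vanishes. The derivative of the function in $\theta$ is $\Im(e^{-i\theta}(z-f))$. So interior points of $J$ contribute to $\MS(M)$ only where $z=f$, and the ends of $J$ contribute only where $z-f\in\R_{\ge0}\beta$. Thus for $y\in U$ the complex $M|_{\{y\}\times\C}$ is locally constant on the complement of finitely many parallel rays, which is connected. Take $z=ic\beta$ with $c\gg0$. Then $\Re(e^{-i\theta}z)=c|\beta|\sin(\theta-\theta_0)$, and the stalks of $r^*\cG$ increase from $0$ to $V$ along $J$. So on $J$ this sheaf is a sum of constant sheaves on half-open intervals, and has no cohomology. Hence $M$ is supported on the rays.

Next we compute $\Re_!M$. Restriction to $\theta=0$ gives a map $\Re_!M\to N(\nu)$. The same map is defined with the constant sheaf $V$, or with $V/\cG$, in place of $\cG$. For $V$ it is clearly an isomorphism. For $V/\cG$ it is an isomorphism too: if $\theta\in J-\{0\}$, then $r$ maps each line $\Re z=\text{const}$ bijectively to $\R$, and on $\R$ the sheaf $V/\cG$ is a sum of sheaves $k_{(-\infty,c]}$, which have no compactly supported cohomology. Hence $\Re_!M\cong N(\nu)$.

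The map $\Re$ is a homeomorphism on each line parallel to $\beta$. So the restriction of $M$ to such a line over $y$ is a direct summand of $N(\nu)|_{\{y\}\times\R}$. It follows that $M$ is a directed sheaf and that the $\tau_a$ are injective.

Finally put $\gamma(\theta)=\Re(e^{-i\theta}\beta)$ and $\gamma_+=\max(\gamma,0)$, so that $J=\{\gamma\ge0\}$. Let $\cG'\subset\cG$ be the translate of $\cG$ by $\ep\gamma_+(\theta)$ in the variable $t$. Then $M_\ep=s_!r^*(\cG/\cG')[1]$. The sheaf $\cG'$ is the increasing union of the translates of $\cG$ by the smooth functions $\frac\ep2\bigl(\gamma+\sqrt{\gamma^2+1/m}\bigr)$. Passing to the limit, we see that $\MS(\cG/\cG')$ lies in the union of the conormal sets of $\Re(e^{-i\theta}(f+a\beta))$ for $a\in[0,\ep]$. The map $s$ is proper on the support of $r^*(\cG/\cG')$. The computation made above for interior points of $J$ now gives the bound for $\MS(M_\ep)$.
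\end{proof}

\section{The global case}

In this section we prove theorem~\ref{section}. Choose a small $\omega'\in E$ such that $\Im\lambda+\omega'$ has periods in $h'\Z$ for some $h'>0$. We obtain
$$\tph\colon\Sigma\to\bT=\C/(\Z+ih'\Z),\qquad d\tph=\lambda+\omega+i\omega',\qquad\Re\tph=\ph .$$
Define $\tLa=\tLa(\tph)\subset T^*(X\times\bT)$ as in the previous section, and let $q\colon X\times\bT\to Y$ be the proper map given by the real part. Choose $\beta=1+i\alpha$ with $\alpha/h'$ irrational. By \eqref{small} and this choice,
\begin{equation}\label{injective}
\parbox{62ex}{for each $\zeta\in\C^\times$ the map $p\mapsto\Re(\zeta\,d\tph(p))$ is injective on the fibers of $\pi$, and the line $\R\beta$ injects into $\bT$.}
\end{equation}

\begin{lem}\label{vanishing}
Let $A,B$ be complexes on $X\times\bT$ with $\MS(A)\subset\tLa+I\beta$ and $\MS(B)\subset\tLa+I'\beta$, where $I$ and $I'$ are disjoint compact intervals. Suppose that $A$ is directed and that some $\tau_\ep$ vanishes on $A$. Then $\Hom(A,B)=0$.
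\end{lem}

\begin{proof}
By \eqref{estimate} and \eqref{injective}, $H=H_X(A,B)$ is locally constant outside the embedded arc $(I'-I)\beta$. The complement of this arc is connected and contains $0$. Take $c$ such that $c+[0,\ep]\beta$ misses the arc. Then $\Hom(A_\ep(c),B)=\Hom(R_{c+(0,\ep]\beta}[1],H)=0$. As $A$ is a direct summand of $A_\ep$, the costalk of $H$ at $c$ vanishes. So $H$ vanishes outside the arc.
\end{proof}

For $U\subset X$ open, let $\cP(U)$ be the category of directed complexes $M$ on $U\times\bT$ such that
$$\MS(q_*M)\subset\La\qquad\text{and}\qquad\MS(M_\ep)\subset\tLa+[0,\ep]\beta\quad\text{for all }\ep>0.$$
It is stable and closed under limits. If $B$ is directed and $\tau_\ep$ vanishes on $B$, the naturality of $\tau_\ep$ gives exact sequences
\begin{equation}\label{ses}
0\to\Hom^{i-1}(M(\ep),B)\to\Hom^i(M_\ep,B)\to\Hom^i(M,B)\to0 .
\end{equation}

\begin{lem}\label{faithful}
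For $M,M'\in\cP(U)$ the functor $\mu q_*$ induces an isomorphism of complexes on $U$
$$\varinjlim_{\ep\to0}\ (p_U)_*\chom(M,M'_\ep)\ \cong\ \pi_*\chom(\mu q_*M,\mu q_*M'),$$
where $p_U\colon U\times\bT\to U$ is the projection.
\end{lem}

\begin{proof}
Fix $x\in U$ and coordinates centered at $x$. By lemma~\ref{sato}(ii) it is enough to show that $q_*$ is bijective on $\Hom^i_{W\times\bT}(M,M'_\ep)$ when $W$ is a small ball around $x$ and $\ep$ is small in terms of $W$. By \eqref{ses} it is enough to show this for $\Hom^i_{W\times\bT}(A,B)$, where $A=M_\ep$ and $B$ is $M'_\ep$ or $M'_\ep(\ep)$. The first choice gives surjectivity and the second gives injectivity.

For $p,p'$ over the same point $y$ put $g=\tph(p')-\tph(p)$. We claim that for each small $W$ there is a $\rho>0$ with the following property.
\begin{equation}\label{milnor}
\parbox{62ex}{Let $y\in\partial W$, $p\ne p'$ and $\zeta\in\C^\times$, and let $\Re(\zeta\,dg)$ be conormal to $\partial W$. Then $g$ has distance at least $\rho$ from $0$ in $\bT$. If $\zeta$ is real, the same holds for $\Re g$ in $\R/\Z$.}
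\end{equation}
We prove the first assertion; the second is proved in the same way with $\Re g$ in place of $g$. The points $p,p'$ are close to points $\xi,\xi'$ over $x$, and we may assume that $g(\xi,\xi')=0$.

If $\xi\ne\xi'$, then $dg=l+o(1)$ and $g=l(y)+o(|y|)$, where the real linear map $l$ is onto by \eqref{injective}. If $|\zeta|=1$ and $\Re(\zeta\,dg)$ is radial, this gives $|\Re(\zeta g)|\ge c|y|$ with $c>0$.

If $\xi=\xi'$, the basic terms cancel and $g=f(p')-f(p)$. Integrating $dg$ along analytic arcs and using the curve selection lemma, we get $|g|=o(|dg|)$ as $g\to0$. The covectors $(y,g;\Re\zeta(dg-dz))$ form a closed subanalytic isotropic set $\Xi$. The estimate shows that all limits of $(y;\Re(\zeta\,dg))$ with $g\to0$ lie in $i^\sharp\Xi$, where $i$ is the inclusion of $z=0$. This set is isotropic \cite[Corollary 8.3.18]{KS}. By the microlocal Bertini--Sard theorem \cite[Proposition 8.3.12]{KS} it contains no non-zero covector conormal to a small sphere. This proves \eqref{milnor}.

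Now take $\ep$ much smaller than $\rho$, and put $H=H_W(A,B)$. By \eqref{estimate} and \eqref{milnor}, $H$ is locally constant on the disc $|c|<\rho$ outside the segment $[-\ep,2\ep]\beta$. It vanishes there, by the argument of lemma~\ref{vanishing}. Hence $H=H_0\oplus H_1$, where $H_0$ is supported on the segment and $H_1$ outside the disc. By the second part of \eqref{milnor}, $\Re_*H_1$ is locally constant on $(-\rho,\rho)$. The argument of lemma~\ref{vanishing}, applied to $\Re_*H=H_W(q_*A,q_*B)$ on $(2\ep,\rho)$, shows that $\Re_*H_1$ vanishes on that interval, and so on $(-\rho,\rho)$.

The map induced by $q_*$ is $\Gamma_{\{0\}}H\to\Gamma_{\{\Re c=0\}}H$. Both sides vanish for $H_1$. They agree for $H_0$, since the segment meets the circle $\Re c=0$ only at $0$.
\end{proof}

Let $\widehat\cP\subset\cP(X)$ consist of those $M$ with $M\cong\varprojlim_a M_a$. It is again stable and closed under limits. Let $M,M'\in\widehat\cP$. Lemma~\ref{vanishing} and \eqref{ses}, with $B=M'_\ep(a+\ep)$, show that $\Hom(M,M'_\ep(a))=0$ for $a>0$. The fiber of $M'_{a+\ep}\to M'_a$ is $M'_\ep(a)$. Hence $\Hom(M,M')=\Hom(M,M'_\ep)$ for every $\ep$. As $X$ is compact, lemma~\ref{faithful} now gives:
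\begin{equation}\label{ff}
\text{The functor $\mu q_*\colon\widehat\cP\to\msh_\Sigma(\fo)$ is fully faithful.}
\end{equation}
Let $\cC$ be its essential image and put $Q=q_*\circ(\mu q_*)^{-1}$. The functors $q_*$ and $\mu$ preserve limits and the action of $H^\bullet(X,\fo)$. So theorem~\ref{section} follows from:

\begin{prop}
Every $F\in\Per_\Sigma(k)$ is of the form $\mu q_*M$ with $M\in\widehat\cP$.
\end{prop}

\begin{proof}
We work over $k$ and restrict scalars at the end. Let $x\in X$. For each $\xi$ over $x$, propositions~\ref{dictionary}(ii) and~\ref{model} give a sheaf on $U\times\C$. Near $\xi$ we have $\tph=f+w$ with $w$ basic. We translate the sheaf by $w$, take its direct image with compact supports to $U\times\bT$, and sum over $\xi$. In this way we get a finite cover $(U_i)$ of $X$ and sheaves $M^i\in\cP(U_i)$, with injective $\tau_a$, together with isomorphisms $\mu q_*M^i\cong F$ over $U_i$.

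We have $\chom^0(M^i,M^j_\ep)=\chom^0(M^i_\ep,M^j_\ep)$. Shrink the cover slightly. By lemma~\ref{faithful}, for $\ep$ small the transition maps of $F$ lift to maps $M^i_\ep\to M^j_\ep$ on the overlaps. For a smaller $\ep$ the lifts satisfy the cocycle condition. So the $M^i_\ep$ glue to a directed sheaf $A$ on $X\times\bT$, and $q_*A$ represents $F$ along $\La$.

Put $\delta=\ep/3$ and $A^j=\operatorname{coker}(\tau_{j\delta}\colon A(j\delta)\to A)$ for $j\le3$. We construct directed sheaves $A^j$ for all $j$, with exact sequences
\begin{gather*}
0\to A^1((j-1)\delta)\to A^j\xrightarrow{\ r_j\ }A^{j-1}\to0,\\
0\to A^{j-1}(\delta)\xrightarrow{\ i_j\ }A^j\to A^1\to0,
\end{gather*}
such that $\tau_\delta=i_j\circ r_j(\delta)$. For $j\le3$ these exist because the $\tau_a$ are injective on the $M^i$. Suppose that $A^j$ is given, with $j\ge3$. The kernel of $r_j(\delta)$ is $A^1(j\delta)$, and $\Hom(A^1,A^1(j\delta))=0$ in all degrees by lemma~\ref{vanishing}. So the class of the second sequence lifts along $r_j(\delta)$. This gives $A^{j+1}$ and both sequences, with $r_{j+1}i_{j+1}=\tau_\delta$.

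The two maps $\tau_\delta$ and $i_{j+1}\circ r_{j+1}(\delta)$ from $A^{j+1}(\delta)$ to $A^{j+1}$ agree after composition with $r_{j+1}$, and they agree on the image of $i_{j+1}(\delta)$. Their difference is therefore a map $A^1(\delta)\to A^1(j\delta)$. It is zero by lemma~\ref{vanishing}, since $j\ge3$. This completes the induction.

Let $M=\varprojlim A^j$. It is directed, and $M\cong\varprojlim M_a$ because this holds for each $A^j$. Let $a\le\delta$. The cokernel of $\tau_a$ on $A^j$ does not depend on $j$, and its kernel is killed by the transition map. So $M_a$ is the cokernel of $\tau_a$ on $A$, which is locally $M^i_a$. In particular
$$\MS(M_a)\subset\tLa+[0,a]\beta,\qquad\MS(q_*M_a)\subset\La\cup(\La+a).$$
For any $a$, and any fine subdivision of $[0,a]$, the complex $M_a$ is an iterated extension of translates of such short pieces. This gives the first inclusion for all $a$. It also gives the second, if we use two subdivisions whose interior points are distinct modulo $\Z$. Hence $q_*M=\varprojlim_{m\in\mathbb N}q_*M_m$ has micro-support in $\La$. Thus $M\in\widehat\cP$, and $\mu q_*M\cong F$ because $M_\delta=A^1$.
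\end{proof}

\section{The K\"ahler case}

From now on $X$ is K\"ahler, with K\"ahler form $\kappa$. We use the following result.
\begin{equation}\label{GS}
\parbox{64ex}{An irreducible local system $V$ over a local field has a continuous norm $\nu$ which, outside a closed set $S$ of Hausdorff codimension at least two, is locally split with pluriharmonic levels $\Re f_a$. The closure $\Sigma$ of the union of the graphs of the $df_a$ is a compact Lagrangian subvariety of $T^*X$.}
\end{equation}
Indeed, irreducibility means that the monodromy fixes no point at infinity of the building of $\mathrm{PGL}(V)$, so an equivariant harmonic map exists \cite[\S2.1]{KSc}. Its regularity and pluriharmonicity are proved in \cite[Theorem 6.4 and \S7]{GS}. The norm on $\det V$ is given by a harmonic $1$-form. For $\Sigma$ see \cite{Ka,E}.

\begin{proof}[Proof of theorem~\ref{all}]
Normalize $h=1$. The germs of $\R/\Z$-valued primitives of $\Re\lambda$ form a covering space of $\Sigma$. The levels of $\nu$ define a finite subcovering over $X-(D\cup S)$. It extends over $X-D$, since $S$ has codimension two. Its closure $L$ is a compact analytic space, with a map $L\to\Sigma$ and a function $t\colon L\to\R/\Z$.

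We first check that $\MS(N(\nu))$ lies in the conormal set of $t$. By continuity, $\nu(v)$ runs along the branches of $t$ everywhere. Outside a subanalytic set $Z\supset D$ of codimension two, the branches cross locally only over a single smooth hypersurface. On each side of it $\nu(v)$ follows one branch. The hypersurface is not contained in $S$, and a basis which splits $\nu$ near one of its points keeps its levels, and so splits $\nu$, along the hypersurface. The same reasoning applies where no branches cross. Thus $\nu$ is locally split off $Z$, and lemma~\ref{removal} applies.

We now move $L$ a little. Let $x\in X$. For each $y\in Y$ over $x$, apply lemma~\ref{germs}, which is local, to the germ of the sheaf of $k$-vector spaces $N(\nu)/N(\nu)_y$. This decomposes the residue space $N(\nu)_{y+}/N(\nu)_y$ according to the points of $L$ over $y$. Lifting bases, we get near $x$ an orthogonal decomposition
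$$V=\bigoplus_{\ell\in L_x}V_\ell ,$$
where the levels of $V_\ell$ come from the germ of $L$ at $\ell$. Let $(V'_\ell)$ be another such decomposition. By lemma~\ref{germs} the components $V_\ell\to V'_{\ell'}$ with $\ell\ne\ell'$ vanish on all residue spaces. So near $x$ they decrease the norm by a definite amount.

For a basic real function $u$ on $L$, define a new norm near $x$ by adding the germ of $u$ at $\ell$ to the norm of $V_\ell$. On the overlap of two such neighborhoods we refine both decompositions and use the last remark. By compactness, the local definitions agree for all small $u$ in any fixed finite dimensional space. The resulting norm is locally split on $X-D$, by lemma~\ref{box}, and its levels are the branches of $t+u$.

The pull-back of the class of $\Re\lambda$ to $L$ is integral. So the classes in $H^1(\Sigma,\R)$ with the same pull-back form an affine subspace defined over $\Q$. We can therefore choose an arbitrarily small $\omega\in E$ such that $\Re\lambda+\omega$ has rational periods and $\omega|_L=du$, where $u$ is basic and depends linearly on $\omega$. Let $\ph\colon\Sigma\to\R/\frac1m\Z$ be a primitive of $\Re\lambda+\omega$. Then $t+u-\ph$ is locally constant on $L$. After changing $u$ by a small locally constant function and replacing $m$ by a multiple, we may assume that it is zero. Over $K'=K(\varpi^{1/m})$ the new norm makes $V\otimes K'$ an object of $\Loc_\ph(X,K')$, and theorem~\ref{main} applies.

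If $\Re\lambda$ has rational periods we take $\omega=0$. If $\Sigma$ is locally irreducible, then $L\to\Sigma$ is a finite covering, so the periods are rational.
\end{proof}

If $\Sigma$ is smooth and its degree is the rank of $V$, then $L=\Sigma$ and no extension of $K$ is needed. The next proposition shows that $\Phi$ respects irreducibility. Together these remarks give the example in the introduction.

\begin{prop}\label{sub}
Fix $\Sigma$ and $r$. If $\omega\in E$ is close enough to $0$, then every local subsystem of an object of $\Loc_\ph(X,K)$ of rank at most $r$ lies in $\Loc_\ph(X,K)$ for the restricted norm.
\end{prop}

\begin{proof}
Let $V'\subset V$ have rank $s$, and let $\psi$ be the norm of a flat generator of $\det V'$. It is defined up to additive constants. Near $y\in X-D$ take a basis as in \eqref{split}. Then
$$\psi=\max_I\Bigl(\nu(P_I)+\sum_{a\in I}\ph_a\Bigr),$$
where the $P_I$ are the Pl\"ucker coordinates of $V'$. If $I$ attains the maximum at $y$, then $V'$ has a basis $v_a+\sum_{b\notin I}c_{ab}v_b$, $a\in I$, with $\nu(c_{ab})+\ph_b\le\ph_a$ at $y$. Call $(a,b)$ a {\em corner} at $y$ if equality holds and $a,b$ belong to different sheets. In that case $I-\{a\}\cup\{b\}$ is also maximal, and $\psi$ is not differentiable at $y$. If there is no corner, the inequalities persist near $y$, and this basis satisfies \eqref{split}. So we have to exclude corners.

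Suppose that corners occur for a sequence $\omega_m\to0$, with functions $\psi_m$ and a fixed $s$. The $\psi_m$ are uniformly Lipschitz. We have $dd^c\psi_m\ge-o(1)\kappa$ on $X-D$, hence on $X$. These currents are exact and $X$ is K\"ahler, so they tend to zero. After passing to a subsequence, $\psi_m$ converges locally uniformly, up to constants, to a pluriharmonic function $\psi_\infty$.

Consider a coordinate segment of length $\rho$ which misses $D$. On it $\psi_m$ is locally a maximum of sums of branches. So its derivative decreases by at most $s$ times the total variation of the sheets of $\Sigma$ along the segment, plus $o(1)$. The sheets are uniformly continuous and subanalytic, so this variation tends to $0$ with $\rho$, uniformly in the segment. Comparing derivatives with difference quotients, we find that the one-sided derivatives of $\psi_m$ converge uniformly to those of $\psi_\infty$. Hence $\sum_{a\in I}d\ph_a(y)\to d\psi_\infty(y)$, uniformly in $y\in X-D$ and in the maximal sets $I$. In particular, the distance between the two sheets of a corner tends to zero.

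Around any $x\in X$ take a small polydisc $\Delta\times\Delta'$, with $\dim\Delta=1$, such that $\partial\Delta\times\overline{\Delta'}$ misses $D$. Over it $\Sigma$ is the disjoint union of its germs at the points $\xi$ over $x$, and $\omega_m=dw_{m,\xi}$ on these germs. For $m$ large there are no corners between different germs, and none near $\partial\Delta\times\overline{\Delta'}$. So the number $s_\xi$ of indices of a maximal set which belong to the germ at $\xi$ does not depend on that set. Hence it does not depend on $y$. The function
$$\chi_m=\psi_m-\sum_\xi s_\xi w_{m,\xi}-\psi_\infty$$
is then plurisubharmonic. Near $\partial\Delta\times\overline{\Delta'}$ its differential is locally one of finitely many fixed real analytic forms, and tends to zero. So it vanishes there for large $m$. By the maximum principle on slightly larger discs, $\chi_m$ is constant. Thus $\psi_m$ is smooth on the polydisc. Finitely many polydiscs cover $X$, and we have a contradiction.
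\end{proof}

We call $F\in\Per_\Sigma(\C)$ {\em simple} if it is non-zero and every map from a non-zero object to $F$ which is injective on microstalks is an isomorphism. Semisimple objects are finite sums of simple ones.

\begin{proof}[Proof of theorem~\ref{HL}]
We may assume that $F$ and $G$ are simple. Take $\fo=\C[[\varpi]]$ and an action to which proposition~\ref{sub} applies for the ranks in question. Put $V=\Phi(F\otimes\fo)$ and $W=\Phi(G\otimes\fo)$, so that $\mu V=F$. A local subsystem $V'\subset V$ lies in $\Loc_\ph(X,K)$, and $\mu V'\to F$ is injective on microstalks. Hence $V$ is irreducible, and so is $W$.

Embed $K$ in $\C$ by a map which fixes the finitely many coordinates of the class $\kappa$. Then $\chom(V,W)$ becomes a semisimple complex local system, and its cohomology satisfies hard Lefschetz by \cite[Lemma 2.6]{Si}. Since $\muhom(F,G)$ is constructible, theorem~\ref{main} identifies $H^\bullet(X,\chom(V,W))$ with $\Ext^\bullet(F,G)\otimes_\C K$.
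\end{proof}

We add a remark on the variable $T$. The sheaf $QF[T^{-1}]$ is a local system on $X$ over $\fo((T))$, and $\Phi F$ is its value at $T=\varpi$. So every $V$ in theorem~\ref{all} lies in a family over the punctured open unit disc, with traces in $\fo((T))$. If $V$ is absolutely irreducible and rigid, with determinant of finite order, then the traces of the adjoint family are constant. They therefore lie in $\fo$, and $V$ is bounded. This is the integrality predicted in \cite{Si}. We mention it as an illustration and claim no priority for it.

\section{Open problems}

The form $\omega$ is needed only because the proof uses a compact torus. We expect that it can be dropped once the value group is large enough.

\begin{conj}
Let $K$ be spherically complete with $|K^\times|=\R_{>0}$. Then $\Per_\Sigma(\fo)$ is equivalent to the category of $K$-local systems with a pluriharmonic norm whose spectral variety lies in $\Sigma$.
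\end{conj}

For perverse sheaves with a non-trivial characteristic variety one should allow $\Sigma$ to be non-compact and asymptotic to that variety. The estimate \eqref{estimate} then no longer applies, and we do not know the right statement.

The assertion of theorem~\ref{HL} makes sense without a cotangent bundle, although our proof depends on the projection to $X$. We end with:

\begin{conj}
Hard Lefschetz holds for the $\Ext$ groups between semisimple microlocal perverse sheaves supported on a projective Lagrangian subvariety of any complex symplectic manifold.
\end{conj}

\end{document}
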